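\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\Cc}{C^\infty_{\mathrm{c}}}
\newcommand{\Ldis}{L_{\mathrm{dis}}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Fix}{Fix}
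\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Transversely hyperbolic foliated flows]{A spectral trace formula for transversely hyperbolic foliated flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a smooth foliation of any codimension on a closed manifold, consider a foliated flow that is transversely hyperbolic: no nonzero covector annihilating the leaves and the orbits has a bounded trajectory. Fixed points are allowed, and no hyperbolicity is required along the leaves. We define a complex of leafwise currents by a condition on their wave front sets, and show that the generator of the flow has discrete spectrum, with finite multiplicities, on its cohomology. The Lefschetz trace formula conjectured by Guillemin and Patterson is proved for these flows, the trace being the sum of $e^{\lambda t}$ over the eigenvalues $\lambda$. It is an exact identity when the transverse structure is analytic or Gevrey, and it holds to all exponential orders in the general smooth case. When the transverse directions are contracted, the usual reduced leafwise cohomology can be used. This applies to every Anosov flow or diffeomorphism whose unstable foliation is smooth.
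\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s:intro}

Let $\FF$ be a smooth foliation on a closed manifold $M$, and let $\phi=\{\phi^t\}$ be a foliated flow (it maps leaves to leaves) with generator $Z$. Guillemin \cite{Gui} and Patterson \cite{Pat} conjectured that the action $\phi^*$ on the leafwise cohomology has a supertrace, equal to the following distribution on $\R_+=(0,\infty)$:
\begin{equation}\label{e:Guillemin}
\sum_c\ell(c)\sum_{k\ge1}
\frac{\det(1-\phi^{k\ell(c)}_*|T_x\FF)}{|\det(1-\phi^{k\ell(c)}_*|T_xM/\R Z)|}\,\delta_{k\ell(c)}
+\sum_{x\in\Fix\phi}\frac{\det(1-\phi^t_*|T_x\FF)}{|\det(1-\phi^t_*|T_xM)|}\;.
\end{equation}
In the first sum, $c$ runs over the closed orbits, $\ell(c)$ is the least period, and $x\in c$. The flow is assumed to be \emph{simple}, meaning that the denominators do not vanish. The case of codimension one is the model for the explicit formulae of number theory in Deninger's program \cite{Den}.

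The conjecture fails for arbitrary flows \cite{DS}, so the problem is to find conditions under which it holds \cite[Section~1.5]{Mum}. It has been established for geodesic flows of locally symmetric spaces by representation theory (see \cite{Juhl}), for algebraic Anosov diffeomorphisms \cite{DD}, for flows transverse to a foliation of codimension one \cite{AK}, and for Riemannian foliations whose reduced cohomology has finite dimension \cite{Mum}. \'Alvarez L\'opez, Kordyukov and Leichtnam studied the spaces of conormal and dual-conormal distributions \cite{AKL1} in order to allow preserved leaves in codimension one \cite{AKL2}. Their Lefschetz distribution combines two cohomologies and is defined by renormalization, not through a spectrum. Our objective is to prove the formula in arbitrary codimension, under a purely dynamical hypothesis, with a single cohomology and with a sum over eigenvalues as the trace.

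Let $\Phi^t$ denote the pull-back of covectors by $\phi^t$, which is a flow on $T^*M$. Let $N^*\FF$ be the annihilator of $T\FF$, and consider the invariant cones
\[
\Sigma=\{\,\xi\in N^*\FF\mid\xi(Z)=0\,\}\;,\quad
\Gamma=\{\,\xi\in\Sigma\setminus0\mid\Phi^t\xi\to0\ \text{as}\ t\to+\infty\,\}\;.
\]
We say that $\phi$ is \emph{transversely hyperbolic} if $\{\Phi^t\xi\mid t\in\R\}$ is unbounded for every $\xi\in\Sigma\setminus0$. The role of the conormal currents is now played by the complex
\begin{equation}\label{e:CC}
\CC=\{\,\text{leafwise currents}\ u\mid\WF(u)\subset\Sigma\setminus\Gamma\,\}\;,
\end{equation}
which is a union of spaces of the kind studied in \cite{DB}. Let $\Theta$ be the generator of $\phi^*$ on $H^i(\CC)$, and let $H^i_\lambda$ be its generalized eigenspace for $\lambda\in\C$.

Suppose that $\phi$ is transversely hyperbolic. We show that the spectrum of $\Theta$ on $H^i(\CC)$ is a discrete set of eigenvalues with $\dim H^i_\lambda<\infty$ (Theorem~\ref{t:spectrum}). No reduction of the cohomology is needed. If $\Gamma=\Sigma\setminus0$, then $\CC$ is the complex of smooth leafwise forms, and the reduced leafwise cohomology has the same generalized eigenspaces.

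The main result is Theorem~\ref{t:exact}. If moreover $\phi$ is simple and the transverse structure is real analytic, or just Gevrey, then
\begin{equation}\label{e:main}
\sum_i(-1)^i\sum_{\lambda\in\C}\dim H^i_\lambda\;e^{\lambda t}
\end{equation}
converges in the space of distributions on $\R_+$, and its sum is \eqref{e:Guillemin}. Only smoothness is required along the leaves. Without the Gevrey condition, for every $A>0$, the terms with $\Re\lambda>-A$ add up to \eqref{e:Guillemin} with a distributional error $O(e^{-At})$. In addition, the associated zeta function is meromorphic on $\C$, and its divisor is given by the numbers $\dim H^i_\lambda$ (Theorem~\ref{t:local}). All of this holds with coefficients in a leafwise flat bundle.

The hypothesis is satisfied in Patterson's setting, namely by any Anosov flow with its strong unstable foliation, provided this is smooth (Corollary~\ref{c:Anosov}). The corresponding problem for Anosov diffeomorphisms was posed by Deitmar and Deninger \cite[Eq.~(1)]{DD}, who solved the algebraic case. We solve it for Gevrey data, and to all exponential orders for smooth data (Theorem~\ref{t:diffeo}). The hypothesis also covers partially hyperbolic flows with a smooth center foliation, and flows with fixed points on foliations of any codimension (Section~\ref{ss:examples}).

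For the foliation by points, our eigenvalues are the Pollicott--Ruelle resonances of an Anosov or Axiom~A flow, and the results are essentially known \cite{GLP,DZ,JZ,Med,JT,Jez2,Jez3}. We borrow several ideas from that theory. The splitting of an operator into a triangular part and a smoothing part is due to Baladi and Tsujii \cite{BT}. Averaged pull-backs serve as parametrices for the orbit complex of an Anosov action in \cite{BGHW}. The weighted Fourier series of the Gevrey case follow J\'ez\'equel \cite{Jez1,Jez3}, and the form of Theorem~\ref{t:local} follows \cite{JZ}. Our Lyapunov function is in the spirit of \cite{Man,Lew}. What makes these tools applicable without hyperbolicity along the leaves is a leafwise version of de~Rham's regularization \cite{dR}. It acts trivially on cohomology, and it confines all singularities to $\Sigma$.

There are three limitations. The foliation must be smooth, which excludes most unstable foliations of Anosov flows. Nothing is claimed at $t=0$. Finally, we do not obtain the exact identity for arbitrary smooth data; such identities can fail for smooth hyperbolic basic sets \cite{Jez1}.

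\section{Preliminaries}\label{s:prelim}

\subsection{Leafwise currents}\label{ss:currents}

Let $n=\dim M$, and fix a Riemannian metric on $M$. Let $E$ be a complex vector bundle over $M$, with a flat connection along the leaves and a linear lift of $\phi$ preserving it. In Section~\ref{s:intro}, $E$ was the trivial line bundle. Put $\Lambda=\bigwedge T^*\FF\otimes E$. The \emph{leafwise currents} are the elements of $C^{-\infty}(M;\Lambda)$. The leafwise differential $d$ commutes with the operators $\phi^{t*}$ and with their generator $\Theta$.

For an operator $H$ of degree $-1$, write $[d,H]=dH+Hd$. The flow of a vector field $X$ tangent to the leaves is lifted to $E$ by parallel transport. Its generator on leafwise currents is then $[d,\iota_X]$.

For a compactly supported complex measure $\nu$ on $[0,\infty)$, in particular for a function $f\in\Cc(\R_+)$, let
\[
\phi^*_\nu=\int\phi^{t*}\,d\nu(t)\;,\quad\hat\nu(\lambda)=\int e^{\lambda t}\,d\nu(t)\;.
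\]
Integrating $\phi^{t*}-e^{\lambda t}=(\Theta-\lambda)\int_0^te^{\lambda(t-\tau)}\phi^{\tau*}\,d\tau$, we get another measure $\nu_\lambda$ of the same kind with
\begin{equation}\label{e:division}
\phi^*_\nu-\hat\nu(\lambda)=(\Theta-\lambda)\,\phi^*_{\nu_\lambda}\;.
\end{equation}

\subsection{Wave front relations}\label{ss:WF}

For an operator $S$, let $\WF'(S)$ be the twisted wave front set of its Schwartz kernel. It will always consist of pairs $(\xi,\eta)$ with $\xi\ne0\ne\eta$. In that case, $S$ acts on smooth and distributional sections, and \cite[Theorems~8.2.12--8.2.14]{Hor}
\[
\WF(Su)\subset\WF'(S)\circ\WF(u)\;,\quad\WF'(S_1S_2)\subset\WF'(S_1)\circ\WF'(S_2)\;.
\]
Our operators are averages of pull-backs,
\[
Su(x)=\int_0^1\int_{\R^q}A_{\omega,\sigma}(x)\,u(F_{\omega,\sigma}(x))\,d\omega\,d\sigma\;,
\]
for smooth families of diffeomorphisms $F_{\omega,\sigma}$ and of bundle homomorphisms $A_{\omega,\sigma}$, the latter compactly supported in $\omega$. Then
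\begin{equation}\label{e:WF}
\WF'(S)\subset\{\,(F_{\omega,\sigma}^*\eta,\eta)\mid
\eta\in T^*_{F_{\omega,\sigma}(x)}M\setminus0,\ \eta(\partial_\omega F_{\omega,\sigma}(x))=0\,\}\;,
\end{equation}
with $(x,\omega,\sigma)\in\supp A$. Indeed, the localized Fourier transform of the kernel is an oscillatory integral in $(x,\omega)$ with phase $k\cdot F_{\omega,\sigma}(x)-l\cdot x$, and \eqref{e:WF} lists its critical points.

\subsection{Flat traces}\label{ss:flat}

If $\WF'(S)$ misses the diagonal, then the kernel of $S$ can be restricted to the diagonal of $M^2$, and the integral of its pointwise trace is the \emph{flat trace} $\Tr^\flat S$. When $S$ preserves the degree, its component of degree $i$ is denoted by $S_i$, and $\Str^\flat S=\sum_i(-1)^i\Tr^\flat S_i$. If $H$ has degree $-1$ and $\WF'(H)$ misses the diagonal, then
\begin{equation}\label{e:commutator}
\Str^\flat[d,H]=0\;.
\end{equation}
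This is clear for smooth kernels, and follows in general by approximation \cite[Theorems~8.2.3 and~8.2.4]{Hor}.

\subsection{Endomorphisms of finite type}\label{ss:finite}

An endomorphism $S$ of a vector space $V$ is said to be of \emph{finite type} at $\mu\in\C$ if there is an invariant splitting $V=V_\mu\oplus V'_\mu$ such that $\dim V_\mu<\infty$, and $S-\mu$ is nilpotent on $V_\mu$ and bijective on $V'_\mu$. By Fitting's lemma, this means that the kernels and cokernels of the maps $(S-\mu)^k$ have bounded finite dimension.

The summands are the kernel and image of $(S-\mu)^k$ for large $k$. So they are preserved by every map commuting with $S$. In particular, a cochain map of finite type at $\mu$ induces a map of finite type in cohomology, with $H(V)_\mu=H(V_\mu)$.

\begin{lem}\label{l:transfer}
Let $S$ and $\widetilde S$ be endomorphisms of $V$ and $\widetilde V$. Suppose that they are intertwined by maps $V\to\widetilde V$ and $\widetilde V\to V$ whose compositions are $S^2$ and $\widetilde S^2$. If $\widetilde S$ is of finite type at $\mu\ne0$, then so is $S$, and $\dim V_\mu=\dim\widetilde V_\mu$.
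\end{lem}

\begin{proof}
$S^2$ is bijective on the kernel and cokernel of $(S-\mu)^k$, and similarly for $\widetilde S$. So the given maps identify these kernels and cokernels.
\end{proof}

\subsection{Gevrey functions}\label{ss:Gevrey}

For $s>1$, a function $u$ is \emph{$s$-Gevrey} if, locally, the norm $\|u\|_{s,R}=\sup_{\beta,x}|\partial^\beta u(x)|/(R^{|\beta|}\beta!^s)$ is finite for some $R$. This class contains the analytic functions, and has partitions of unity and mollifiers. It is stable under products, composition, inverse functions and solution of ordinary differential equations \cite{Kom1,Kom2}. For $u$ supported in a fixed compact set, integration by parts bounds its Fourier transform by $C\|u\|_{s,R}\exp(-c|k|^{1/s})$, with $c>0$ depending on $R$.

\section{Transversely hyperbolic flows}\label{s:hyperbolic}

\subsection{Lyapunov functions}

A \emph{Lyapunov function} is a function $G:T^*M\to\R$, positively homogeneous of degree one and smooth off the zero section, such that
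\begin{equation}\label{e:Lyapunov}
\frac d{dt}G(\Phi^t\xi)\ge|\Phi^t\xi|\quad(\xi\in\Sigma)\;.
\end{equation}

\begin{prop}\label{p:Lyapunov}
$\phi$ is transversely hyperbolic if and only if it has a Lyapunov function $G$. In this case, $\Gamma$ consists of the $\xi\in\Sigma\setminus0$ with $G(\Phi^t\xi)\le0$ for all $t$.
\end{prop}

\begin{proof}
Suppose that $\phi$ is transversely hyperbolic. By compactness, there is some $\tau_0>0$ such that $\max_{|t|\le\tau_0}|\Phi^t\xi|\ge2|\xi|$ for all $\xi\in\Sigma$. For $\xi\ne0$, the numbers $m_j=\max_{|t|\le j\tau_0}|\Phi^t\xi|$ therefore satisfy $m_j\ge2m_{j-1}$. So $m_j\ge2^j|\xi|$, and this maximum is attained within distance $\tau_0$ of $\pm j\tau_0$. Taking $\tau=j\tau_0$ with $j$ large, we get $|\Phi^\tau\xi|+|\Phi^{-\tau}\xi|\ge3|\xi|$ on $\Sigma$. Then
\[
G(\xi)=\int_0^\tau\big(|\Phi^t\xi|-|\Phi^{t-\tau}\xi|\big)\,dt
\]
is a Lyapunov function, because its derivative along $\Phi$ is $|\Phi^\tau\xi|+|\Phi^{-\tau}\xi|-2|\xi|$.

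Now let $G$ be any Lyapunov function and $\xi\in\Sigma\setminus0$. If $G(\Phi^t\xi)$ is bounded on a half-line, then $|\Phi^t\xi|$ is integrable there. It tends to zero at the end of that half-line because its logarithm is Lipschitz. So a bounded trajectory would give a strictly increasing function $G(\Phi^t\xi)$ with limit $0$ at both ends, which is absurd. The same observation gives the description of $\Gamma$.
\end{proof}

From now on, $\phi$ is transversely hyperbolic and $G$ is a Lyapunov function.

\subsection{The complex $\CC_G$}

Let
\[
\CC_G=\{\,u\in C^{-\infty}(M;\Lambda)\mid\WF(u)\subset\Sigma\cap\{G\ge0\}\,\}\;.
\]
This subcomplex of $\CC$ is preserved by $\Theta$ and the operators $\phi^*_\nu$. By Proposition~\ref{p:Lyapunov}, $\Sigma\setminus(\Gamma\cup0)$ is the increasing union of the relatively open cones $\Sigma\cap\{G\circ\Phi^\tau>0\}$. Since wave front sets are compact modulo scaling, we get the increasing union
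\begin{equation}\label{e:union}
\CC=\bigcup_{\tau\ge0}\phi^{-\tau*}\CC_G\;.
\end{equation}
If $\Gamma=\Sigma\setminus0$, then $\CC=\CC_G=C^\infty(M;\Lambda)$.

\subsection{Regularization along the leaves}\label{ss:regularization}

Take vector fields $X_1,\dots,X_q$ spanning $T\FF$. For $v\in\R^q$, let $\psi_v$ be the time-one map of $X_v=\sum_jv_jX_j$, and let $\Psi_v$ be the pull-back of covectors by $\psi_v$. Since $[X_v,Z]$ is tangent to the leaves, so is $\psi_{v*}Z-Z$. Thus $\Psi_v$ preserves both $N^*\FF$ and $\Sigma$.

Fix $t_0>0$. For $\eta\in\Sigma$ and $t\ge t_0$, \eqref{e:Lyapunov} gives
\[
G(\Phi^t\eta)-G(\eta)\ge\int_0^t|\Phi^\tau\eta|\,d\tau\ge c\,(|\eta|+|\Phi^t\eta|)\;,
\]
where $c>0$ depends only on $t_0$. Hence there are $\epsilon,\gamma>0$ such that
\begin{equation}\label{e:key}
G(\xi)-G(\eta)\ge2\gamma\,(|\xi|+|\eta|)\quad
\text{if}\quad\xi=\Psi_v\Phi^t\eta\;,\ \eta\in\Sigma\;,\ t\ge t_0\;,\ |v|\le\epsilon\;.
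\end{equation}
We also take $\epsilon$ so small that the vectors $\partial_{v_j}\psi_v(x)$ span $T_{\psi_v(x)}\FF$ for $|v|\le\epsilon$. Choose $\rho\in\Cc(\{|v|<\epsilon\})$ with integral one, and define
\[
K=\int\rho(v)\,\psi_v^*\,dv\;,\quad
h=\int_0^1\int\rho(v)\,\psi_{\sigma v}^*\,\iota_{X_v}\,dv\,d\sigma\;.
\]
Then $K=1+[d,h]$. For $f\in\Cc(\R_+)$ supported in $[t_0,\infty)$, our main tool is the cochain map
\[
T=K\phi^*_f\;.
\]

By \eqref{e:WF}, the relations of $h$, $K$ and $\phi_f^*$ consist of pairs of the respective forms
\[
(\Psi_v\eta,\eta)\;;\qquad(\Psi_v\eta,\eta)\ \text{with}\ \eta\in N^*\FF\;;\qquad
(\Phi^t\eta,\eta)\ \text{with}\ \eta(Z)=0\;;
\]
where $|v|\le\epsilon$ and $t\in\supp f$. The maps $\Psi_v$ and $\Phi^t$ preserve $N^*\FF$ and $\Sigma$. Therefore \emph{any product of these operators that contains both $K$ and $\phi_f^*$ has its relation in $\Sigma\times\Sigma$}. In particular, $\WF'(T)$ consists of pairs $(\xi,\eta)$ as in \eqref{e:key}.

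It also follows from \eqref{e:key} that $T$ and $h\phi_f^*$ preserve $\CC_G$. Since $T-\phi_f^*=[d,h\phi^*_f]$, the operators $T$ and $\phi^*_f$ induce the same map on $H(\CC_G)$.

\subsection{The Lefschetz distribution}

By \eqref{e:key}, the relation of every $T^m$ ($m\ge1$) misses the diagonal. Define
\[
\langle\Ldis,f\rangle=\Str^\flat(K\phi_f^*)\quad(f\in\Cc(\R_+))\;,
\]
using any $t_0\le\min\supp f$. Continuity in $f$ will be seen in Section~\ref{ss:determinants}.

\begin{prop}\label{p:Ldis}
$\Ldis$ is independent of the choices, and
\begin{equation}\label{e:powers}
\Str^\flat T^m=\langle\Ldis,f^{*m}\rangle\;.
\end{equation}
If $\phi$ is simple, then $\Ldis$ is the distribution \eqref{e:Guillemin}, with each term multiplied by the trace of the corresponding map $\phi^{t*}$ on $E_x$.
\end{prop}

\begin{proof}
Let $K'$ and $h'$ be defined with other choices. Then
\[
K'K\phi_f^*-K\phi_f^*=[d,h'K\phi_f^*]\;,\quad K'K\phi_f^*-K'\phi_f^*=[d,K'h\phi_f^*]\;.
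\]
The relations involved consist of pairs $(\Psi'_w\Psi_v\Phi^t\eta,\eta)$ with $\eta\in\Sigma$. By \eqref{e:key} and compactness, they miss the diagonal if the radius $\epsilon'$ of $K'$ is small enough. So $K$ gives the same value as every such $K'$, by \eqref{e:commutator}. This proves the independence.

Next, $T^m-K\phi^*_{f^{*m}}=[d,H]$ with $H=\sum_{j=1}^{m-1}T^jh(\phi_f^*)^{m-j}$. The function $G$ increases strictly along $\WF'(H)$, giving \eqref{e:powers}.

Finally, simplicity means that no $\Phi^t$ ($t>0$) fixes a nonzero covector annihilating $Z$. Then $\WF'(\phi_f^*)$ misses the diagonal, and so does $\WF'(h\phi_f^*)$ for small $\epsilon$, by compactness. Hence $\langle\Ldis,f\rangle=\Str^\flat\phi_f^*$. This flat trace is computed by the Atiyah--Bott--Guillemin formula \cite{Gui}, \cite[Chapter~VI]{GS}. That formula is \eqref{e:Guillemin} with the pointwise supertraces as numerators, and the supertrace of $\phi^{t*}$ on $\Lambda_x$ is $\det(1-\phi^t_*|T_x\FF)\tr(\phi^{t*}|E_x)$.
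\end{proof}

\section{The operator $T$}\label{s:T}

In this section, $f$ is supported in a fixed compact interval of $[t_0,\infty)$, and the constants do not depend on $f$.

\subsection{Fourier coefficients}\label{ss:Fourier}

Fix finitely many charts with values in $(0,2\pi)^n\subset\mathbb T^n$, over which $\Lambda$ is trivial as a graded bundle. Fix also compact subsets of their domains whose interiors cover $M$. Take finitely many smooth real functions $\theta_\alpha$ with $\sum_\alpha\theta_\alpha^2=1$, each supported in one of those compact sets, whose chart is denoted by $x_\alpha$.

Choose $y_\alpha\in\supp\theta_\alpha$. For $k\in\R^n$, put $G_\alpha(k)=G(k\cdot dx_\alpha(y_\alpha))$. If the supports are small enough, there are $c,C_0>0$ such that every covector $\xi=k\cdot dx_\alpha(y)$ with $y\in\supp\theta_\alpha$ satisfies
\begin{equation}\label{e:frames}
|G(\xi)-G_\alpha(k)|\le\gamma|\xi|\;,\quad\gamma|\xi|\ge2c|k|\;,\quad|G_\alpha(k)|\le C_0|k|\;.
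\end{equation}

For an index $a=(\alpha,k)$ with $k\in\Z^n$, write $|a|=|k|$ and $G_a=G_\alpha(k)$. Define
\[
(Pu)_a=(2\pi)^{-n}\int\theta_\alpha u\,e^{-ik\cdot x_\alpha}\,dx_\alpha\;,\quad
Qw=\sum_a\theta_\alpha\,e^{ik\cdot x_\alpha}\,w_a\;.
\]
Then $QP=1$. The map $P$ sends smooth sections, $L^2$ sections and currents to vector-valued families that are rapidly decreasing, square summable and of polynomial growth, respectively, and $Q$ goes in the opposite direction. Let $\bT=PTQ$, with entries $\bT_{ba}$. We have $\bT^m=PT^mQ$ and $\|\bT\|_{\ell^2}\le C\|f\|_{L^1}$.

\begin{lem}\label{l:entries}
If $G_b-G_a\le c\,(|a|+|b|)$, then, for every $p\in\mathbb N$,
\[
|\bT_{ba}|\le C_p\|f\|_{C^p}(1+|a|+|b|)^{-p}\;.
\]
If $M$, $\FF$, $E$, $\phi$ and all choices made to define $\bT$ are $s$-Gevrey, then, under the same condition and for every $R$, there are $C,c'>0$ such that
\[
|\bT_{ba}|\le C\|f\|_{s,R}\exp\big(-c'(|a|+|b|)^{1/s}\big)\;.
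\]
\end{lem}

\begin{proof}
Let $a=(\alpha,k)$ and $b=(\beta,l)$. Then $\bT_{ba}$ is an oscillatory integral in $(x,t,v)$ with phase
\[
k\cdot x_\alpha(\phi^t\psi_v(x))-l\cdot x_\beta(x)\;.
\]
Its amplitude is $f(t)\rho(v)\theta_\beta(x)\theta_\alpha(\phi^t\psi_v(x))$ times a fixed smooth matrix.

Allow real vectors $(k,l)\ne0$, and consider a critical point on the support. Let $\eta=k\cdot dx_\alpha$ at $\phi^t\psi_v(x)$ and $\xi=l\cdot dx_\beta$ at $x$. The derivatives in $v$, $t$ and $x$ give $\eta\in N^*\FF$, $\eta(Z)=0$ and $\xi=\Psi_v\Phi^t\eta$. By \eqref{e:key} and \eqref{e:frames},
\[
G_\beta(l)-G_\alpha(k)\ge\gamma\,(|\xi|+|\eta|)\ge2c\,(|k|+|l|)\;.
\]
So there is no critical point when $(k,l)$ lies in the closed cone of the statement. The first estimate follows by integration by parts, uniformly over the unit vectors of that cone.

In the Gevrey case, use a Gevrey partition of unity to localize near any point and any unit vector of the cone. There the normalized phase can be taken as one of the coordinates, with Gevrey dependence on the unit vector. The integral becomes the Fourier transform of a Gevrey function, to which Section~\ref{ss:Gevrey} applies.
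\end{proof}

\subsection{A triangular decomposition}

Let $\vartheta(y)=\sign(y)\log(1+|y|)$, and grade the indices by the integers
\[
j(a)=\big\lfloor\vartheta(G_a)\,(1+C_0)/c\big\rfloor\;.
\]
If $G_b-G_a>c\,(|a|+|b|)$, then $|a|+|b|\ge1$, and
\[
\vartheta(G_b)-\vartheta(G_a)\ge\frac{c\,(|a|+|b|)}{1+C_0(|a|+|b|)}\ge\frac c{1+C_0}\;,
\]
so $j(b)>j(a)$. Write $\bT=\bB+\bR$, where $\bB$ keeps the entries with $j(b)>j(a)$ and $\bR$ keeps the others. Thus Lemma~\ref{l:entries} applies to all entries of $\bR$.

For $N\ge0$, let $\ell^2_N$ be the Hilbert space with norm $\|w\|_N^2=\sum_ae^{-2Nj(a)}|w_a|^2$. The weights and their inverses have polynomial growth in $|a|$.

\begin{lem}\label{l:triangular}
For $N>0$, we have $\|\bB\|_N\le\|\bT\|_0/(e^N-1)$. For $N,N'\ge0$, the operator $\bR:\ell^2_N\to\ell^2_{N'}$ is of trace class, with trace norm at most $C\|f\|_{C^p}$ for some $C$ and $p$ depending on $N$ and $N'$.
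\end{lem}

\begin{proof}
Let $E_j$ be the projection to the indices of grade $j$. Then $\bB$ is the sum over $m\ge1$ of the operators $\sum_jE_{j+m}\bT E_j$. Their norm is at most $\|\bT\|_0$ on $\ell^2_0$, and hence at most $e^{-Nm}\|\bT\|_0$ on $\ell^2_N$. The second assertion follows by summing the weighted entries of $\bR$.
\end{proof}

\subsection{Determinants}\label{ss:determinants}

Fix a degree $i$, which is omitted from the notation of the matrices. The operator $\bT^m-\bB^m$ is of trace class on $\ell^2_N$, and the diagonal entries of $\bB^m$ vanish. So the diagonal entries of $\bT^m$ are absolutely summable, and we claim that
\begin{equation}\label{e:traces}
\Tr^\flat T_i^m=\sum_a\tr(\bT^m)_{aa}=\Tr(\bT^m-\bB^m)\;.
\end{equation}
To see the first equality, push the trace of the kernel of $\theta_\alpha T_i^m\theta_\alpha$ forward to $\mathbb T^n$ by $(x,y)\mapsto x_\alpha(x)-x_\alpha(y)$. The resulting distribution has the numbers $\tr(\bT^m)_{aa}$, $a=(\alpha,k)$, as Fourier coefficients. It is smooth around $0$ because $\WF'(T^m)$ misses the diagonal, and its value at $0$ is $\Tr^\flat(\theta_\alpha T_i^m\theta_\alpha)$. Now sum over $k$ and $\alpha$.

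For $m=1$, \eqref{e:traces} and Lemma~\ref{l:triangular} show that $\Ldis$ is a distribution.

For $|y|\,\|\bB\|_N<1$, consider the Fredholm determinant on $\ell^2_N$,
\begin{equation}\label{e:det}
D_i(f;y)=\det\big((1-y\bB)^{-1}(1-y\bT)\big)=\det\big(1-y(1-y\bB)^{-1}\bR\big)
\end{equation}
(see \cite[Chapter~IV]{GK}). Its logarithmic derivative is the trace of $\bB(1-y\bB)^{-1}-\bT(1-y\bT)^{-1}$. Hence, for small $y$,
\begin{equation}\label{e:logdet}
\log D_i(f;y)=-\sum_{m\ge1}\frac{y^m}m\Tr^\flat T_i^m\;.
\end{equation}
Since $\|\bB\|_N\to0$ as $N\to\infty$, this defines an entire function of $y$, independent of $N$.

By analytic Fredholm theory, the spectrum of $\bT$ in $\{|\mu|>\|\bB\|_N\}$ consists of isolated eigenvalues of finite multiplicity. If $\Pi$ is the Riesz projection of finitely many of them, then
\begin{equation}\label{e:factor}
D_i(f;y)=\det\big((1-y\bB)^{-1}(1-y\bT(1-\Pi))\big)\,\det(1-y\bT\Pi)\;.
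\end{equation}
In particular, the algebraic multiplicity of $\mu$ is the order of $D_i(f;\cdot)$ at $1/\mu$.

\subsection{Action of $T$ on $\CC_G$}

\begin{prop}\label{p:Riesz}
$T$ is of finite type on $\CC^i_G$ at every $\mu\ne0$, and $\dim(\CC^i_G)_\mu$ is the order of $D_i(f;\cdot)$ at $1/\mu$.
\end{prop}

\begin{proof}
Let $\HH$ be the space of families that belong to $\ell^2_N$ for all large $N$. Take $N_0$ such that $\|\bB\|_N<|\mu|$ for all $N\ge N_0$. If $N,N'\ge N_0$, $w\in\ell^2_N$ and $(\bT-\mu)w\in\ell^2_{N'}$, then
\[
w=(\bB-\mu)^{-1}\big((\bT-\mu)w-\bR w\big)\in\ell^2_{N'}\;,
\]
because the same Neumann series gives the inverse in both spaces. Thus the generalized eigenspace of $\bT$ for $\mu$ is the same in all $\ell^2_N$ with $N\ge N_0$. Moreover, for each $N_1\ge N_0$, the splitting of $\ell^2_{N_1}$ at $\mu$ restricts to a splitting of $\bigcap_{N\ge N_1}\ell^2_N$ with the same properties. So $\bT$ is of finite type at $\mu$ on $\HH$, with the stated multiplicity. By Lemma~\ref{l:transfer}, it only remains to check that
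\[
PT(\CC^i_G)\subset\HH\;,\quad TQ(\HH)\subset\CC^i_G\;.
\]

If $u\in\CC^i_G$, then $G\ge2\gamma|\cdot|$ on $\WF(Tu)$ by \eqref{e:key}. By \eqref{e:frames}, $(PTu)_a$ is rapidly decreasing on $\{G_a\le c|a|\}$. It has polynomial growth on the other indices, where $e^{j(a)}$ grows like a positive power of $|a|$. Hence $PTu\in\HH$.

If $w\in\HH$, then $w_a$ is rapidly decreasing on $\{G_a\le-\delta|a|\}$ for every $\delta>0$. So $\WF(Qw)$ consists of covectors $k\cdot dx_\alpha(y)$ with $y\in\supp\theta_\alpha$ and $G_\alpha(k)\ge0$. They satisfy $G\ge-\gamma|\cdot|$ by \eqref{e:frames}. Then \eqref{e:key} gives $TQw\in\CC^i_G$.
\end{proof}

\section{Spectrum on the leafwise cohomology}\label{s:spectrum}

\subsection{Generalized eigenspaces}

Recall that $H^i_\lambda$ is the generalized eigenspace of $\Theta$ in $H^i(\CC)$.

\begin{prop}\label{p:eigenspaces}
$\Theta$ is of finite type at every $\lambda\in\C$ on both $H^i(\CC_G)$ and $H^i(\CC)$, and the inclusion $\CC_G\subset\CC$ identifies the generalized eigenspaces. For $\mu\ne0$, the generalized eigenspace $(\CC_G)_\mu$ of $T$ satisfies
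\begin{equation}\label{e:eigenspaces}
H^i\big((\CC_G)_\mu\big)\cong\bigoplus_{\hat f(\lambda)=\mu}H^i_\lambda\;.
\end{equation}
If $\Gamma=\Sigma\setminus0$, then $\Theta$ is also of finite type on the reduced cohomology $\bar H^i(\FF;E)$ of $C^\infty(M;\Lambda)$, with the same generalized eigenspaces.
\end{prop}

\begin{proof}
Let $V=H^i(\CC_G)$. By Proposition~\ref{p:Riesz} and Section~\ref{ss:regularization}, $\phi_f^*$ is of finite type on $V$ at $\mu$, with $V_\mu=H^i((\CC_G)_\mu)$. Both $V_\mu$ and $V'_\mu$ are preserved by $\Theta$ and by all operators $\phi^*_\nu$.

By \eqref{e:division}, $\phi^*_\nu-\hat\nu(\lambda)$ is nilpotent on any invariant subspace where $\Theta-\lambda$ is nilpotent. Since $\dim V_\mu<\infty$, it follows that $V_\mu$ is the sum of the generalized eigenspaces of $\Theta$ with $\hat f(\lambda)=\mu$. Also by \eqref{e:division}, $\Theta-\lambda$ is bijective on $V'_\mu$ if $\hat f(\lambda)=\mu$. For any $\lambda$, we can choose $f$ with $\hat f(\lambda)\ne0$. So $\Theta$ is of finite type on $V$ at every $\lambda$.

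By \eqref{e:union}, $H^i(\CC)$ is the inductive limit of copies of $V$, with the maps $\phi^{\tau*}$ ($\tau\ge0$) as connecting maps. They commute with $\Theta$. They are bijective on its generalized eigenspace for $\lambda$, because $\phi^{\tau*}-e^{\lambda\tau}$ is nilpotent there. Passing to the limit gives the assertions about $H^i(\CC)$.

If $\Gamma=\Sigma\setminus0$, then $\CC_G=C^\infty(M;\Lambda)$ is a Fr\'echet space. The subspace $(\CC_G)'_\mu$ is the image of a continuous operator and has finite codimension, so it is closed. Hence the splitting is topological, and $T-\mu$ is a topological automorphism of $(\CC_G)'_\mu$. Therefore the argument given for $V$ applies to the reduced cohomology, with the same subspace $V_\mu$.
\end{proof}

We will write $\chi(\lambda)=\sum_i(-1)^i\dim H^i_\lambda$. By \eqref{e:eigenspaces},
\begin{equation}\label{e:Euler}
\sum_i(-1)^i\dim(\CC^i_G)_\mu=\sum_{\hat f(\lambda)=\mu}\chi(\lambda)\;.
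\end{equation}

\subsection{Leafwise perturbations}

\begin{prop}\label{p:perturbation}
Let $Y$ be a sufficiently $C^1$-small vector field tangent to the leaves, and let $\phi'$ be the flow of $Z+Y$, lifted to $E$ so that $\Theta'=\Theta+[d,\iota_Y]$. Then $\phi'$ is transversely hyperbolic, and it has the same numbers $\dim H^i_\lambda$ and the same distribution $\Ldis$ as $\phi$.
\end{prop}

\begin{proof}
Both flows have the same $\Sigma$, and $2G$ is a Lyapunov function for both. So they share the complex $\CC_G$, and $\Theta'=\Theta$ on its cohomology. By Proposition~\ref{p:eigenspaces}, the multiplicities agree.

Duhamel's formula gives $K\phi'^{\,*}_f-K\phi^*_f=[d,H]$, where
\[
H=K\int_0^1\int tf(t)\,(\phi'^{\,\sigma t})^*\,\iota_Y\,(\phi^{(1-\sigma)t})^*\,dt\,d\sigma\;.
\]
This is an average of pull-backs by $F=\phi^{(1-\sigma)t}\phi'^{\,\sigma t}\psi_v$. The vectors $\partial_{v_j}F$ span $T\FF$, and $\partial_tF\equiv Z$ modulo $T\FF$. So \eqref{e:WF}, with $\omega=(t,v)$, gives $\WF'(H)\subset\Sigma\times\Sigma$. For small $\epsilon$, the function $G$ increases strictly along this relation, and \eqref{e:commutator} applies.
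\end{proof}

\subsection{The functions $D_i(z)$}\label{ss:Dz}

Fix $g\in\Cc(\R_+)$ with $g\ge0$ and $\int g=1$. Apply Section~\ref{s:T} to $f_z=e^{-zt}g$ ($z\in\C$), obtaining operators $T(z)$ and $\bT(z)=\bB(z)+\bR(z)$. Note that $\hat f_z(\lambda)=\hat g(\lambda-z)$. By \eqref{e:det}, the functions $D_i(z)=D_i(f_z;1)$ are entire. Let $D=\prod_iD_i^{(-1)^i}$. Below, the exponent $p$ may change from one estimate to another.

\begin{lem}\label{l:growth}
There is some $A_0>0$ such that, for $\Re z\ge A_0$,
\begin{equation}\label{e:right}
|\Tr^\flat T_i(z)^m|\le Cm^22^{-m}(1+|z|)^p\;,
\end{equation}
and $D_i(z)\ne0$. For every $A>0$, the number of zeros of $D_i$ in the rectangle $\{|\Re z|\le A,\ |\Im z|\le R\}$, and the integral of $\big|\log|D_i|\big|$ over it, grow at most polynomially in $R$.
\end{lem}

\begin{proof}
For large $\Re z$, we have $\|\bT(z)\|_0\le1/2$, and hence $\|\bB(z)\|_1\le1/2$. Use the identity
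\[
\bT^m-\bB^m=\sum_{j+k=m-1}\bB^j\bR\bB^k+\sum_{j+k+l=m-2}\bB^j\bR\bT^l\bR\bB^k\;,
\]
where $\bB$ acts on $\ell^2_1$ and $\bT$ on $\ell^2_0$. Then \eqref{e:right} follows from Lemma~\ref{l:triangular} and \eqref{e:traces}. So \eqref{e:logdet} converges at $y=1$, and $|\log D_i(z)|\le C(1+|z|)^p$ for $\Re z\ge A_0$.

On any half-plane $\Re z\ge-A'$, choose $N$ so that $\|\bB(z)\|_N\le1/2$. By \eqref{e:det} and Lemma~\ref{l:triangular}, $\log|D_i(z)|\le C(1+|z|)^p$ there. Now apply Jensen's formula and the sub-mean-value inequality to discs of a fixed large radius centered on the line $\Re z=A_0$.
\end{proof}

\begin{lem}\label{l:orders}
For every $z_0\in\C$, we have $\ord_{z_0}D_i\ge\dim H^i_{z_0}$ and
\[
\ord_{z_0}D=\sum_{\hat g(\lambda-z_0)=1}\chi(\lambda)\,\ord_{z=z_0}\big(1-\hat g(\lambda-z)\big)\;.
\]
\end{lem}

\begin{proof}
Take $N$ large, and a small disc $\Delta$ centered at $1$ whose closure contains no other point of the spectrum of $\bT(z_0)$. For $z$ near $z_0$, there is no spectrum of $\bT(z)$ on $\partial\Delta$, and the Riesz projection of $\Delta$ is holomorphic in $z$. By \eqref{e:factor} and Proposition~\ref{p:Riesz},
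\[
D_i(z)=u_i(z)\prod_{\mu\in\Delta}(1-\mu)^{\dim(\CC^i_G)_\mu}\;,
\]
where the eigenspaces are those of $T(z)$, and $u_i$ is holomorphic without zeros.

For an eigenvalue $\lambda$ of $\Theta$, the number $\hat g(\lambda-z)$ cannot meet $\partial\Delta$, by \eqref{e:eigenspaces}. So it lies in $\Delta$ just when $\hat g(\lambda-z_0)=1$. Now \eqref{e:Euler} gives the formula for $D$. Since $\hat g(0)=1$, \eqref{e:eigenspaces} also gives $|D_i(z)|\le C|1-\hat g(z_0-z)|^{\dim H^i_{z_0}}$, which proves the inequality.
\end{proof}

Proposition~\ref{p:eigenspaces} and Lemmas~\ref{l:growth} and~\ref{l:orders} yield the following.

\begin{thm}\label{t:spectrum}
Let $\phi$ be transversely hyperbolic. Then $\Theta$ is of finite type on $H^i(\CC)$ at every $\lambda\in\C$. Its eigenvalues form a discrete subset of a left half-plane, and $\Theta-\lambda$ is bijective for all other $\lambda$. In every vertical strip, the number of eigenvalues with $|\Im\lambda|\le R$, counted with multiplicity, grows at most polynomially in $R$. If $\Gamma=\Sigma\setminus0$, the same holds on $\bar H^i(\FF;E)$, with the same generalized eigenspaces.
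\end{thm}

\section{Trace formula}\label{s:trace}

\subsection{Smooth case}

For $A\in\R$ and $f\in\Cc(\R_+)$, let
\[
\|f\|_{A,p}=\sum_{j\le p}\int_0^\infty e^{-At}|f^{(j)}(t)|\,dt\;.
\]
Then $|\hat f(z)|\le C(1+|z|)^{-p}\|f\|_{A,p}$ for $\Re z\le-A$.

With $g$ as in Section~\ref{ss:Dz}, we have $|\hat g(w)|<1$ if $\Re w\le0$ and $w\ne0$. Moreover $\hat g$ is rapidly decreasing in vertical strips, and $\hat g'(0)>0$. So there is some $b>0$ such that the only zero of $1-\hat g$ in $\{\Re w\le b\}$ is a simple zero at $0$. The smooth function
\[
r(t)=t\sum_{m\ge1}\frac{g^{*m}(t)}m
\]
satisfies $\int r(t)e^{wt}\,dt=\hat g'(w)/(1-\hat g(w))$ for $\Re w<0$. Moving the contour of the inversion formula to $\Re w=b$, we see that $r-1$ and all its derivatives are $O(e^{-bt})$.

\begin{lem}\label{l:inversion}
For $x\ge A_0+1$ and $f\in\Cc(\R_+)$,
\begin{equation}\label{e:inversion}
\langle\Ldis,rf\rangle=\frac1{2\pi i}\int_{\Re z=x}\frac{D'(z)}{D(z)}\,\hat f(z)\,dz\;.
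\end{equation}
Consequently, for $A_1=A_0+1$ and every $t_1>0$, there are $C$ and $p$ such that
\begin{equation}\label{e:apriori}
|\langle\Ldis,f\rangle|\le C\|f\|_{-A_1,p}\quad(f\in\Cc((t_1,\infty)))\;.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{e:powers} and \eqref{e:logdet}, for $\Re z\ge A_0$,
\begin{equation}\label{e:logD}
\log D(z)=-\sum_{m\ge1}\frac1m\langle\Ldis,e^{-zt}g^{*m}\rangle\;.
\end{equation}
Differentiate in $z$, multiply by $\hat f(z)$, and use $f(t)=\frac1{2\pi i}\int\hat f(z)e^{-zt}\,dz$. The sum and the integral can be interchanged by \eqref{e:right} and Cauchy's estimates. This gives \eqref{e:inversion}, and hence $|\langle\Ldis,rf\rangle|\le C\|f\|_{-A_1,p}$. Since $1/r$ is bounded with all its derivatives for large $t$, \eqref{e:apriori} follows.
\end{proof}

Let $\kappa$ be a smooth function on $\R_+$ that vanishes near $0$ and equals $1$ for large $t$. By \eqref{e:apriori}, we can define the \emph{zeta function}
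\[
\zeta(z)=\exp\big\langle\Ldis,\kappa(t)\,e^{-zt}/t\big\rangle\quad(\Re z>A_1)\;.
\]
Changing $\kappa$ multiplies it by an entire function without zeros.

\begin{thm}\label{t:local}
Let $\phi$ be transversely hyperbolic. For all $A,t_1>0$, there are $C$ and $p$ such that, for all $f\in\Cc((t_1,\infty))$,
\[
\Big|\langle\Ldis,f\rangle-\sum_{\Re\lambda>-A}\chi(\lambda)\,\hat f(\lambda)\Big|\le C\|f\|_{A,p}\;,
\]
where the sum converges absolutely. Moreover $\zeta$ extends meromorphically to $\C$, with $\ord_\lambda\zeta=-\chi(\lambda)$ for all $\lambda$.
\end{thm}

\begin{proof}
Absolute convergence follows from Theorem~\ref{t:spectrum}. Fix $A_1$ as in Lemma~\ref{l:inversion}; all eigenvalues satisfy $\Re\lambda<A_1$. Now replace $g(t)$ with $\delta^{-1}g(t/\delta)$, where $b/\delta>A+A_1+3$. This replaces $r(t)$ with $r(t/\delta)$, and $b$ with $b/\delta$. In the rest of the proof, $r$, $D$ and $A_0$ refer to the new function $g$.

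This rescaling has two effects. First, by \eqref{e:apriori},
\begin{equation}\label{e:error}
|\langle\Ldis,(1-r)f\rangle|\le C\|f\|_{A,p}\;.
\end{equation}
Second, if $\lambda$ is an eigenvalue and $\Re z>-A-3$, then $\hat g(\lambda-z)=1$ only for $z=\lambda$. So $\ord_zD=\chi(z)$ in this half-plane, by Lemma~\ref{l:orders}. Thus the Laplacian of $\log|D|$ is $2\pi\sum_\lambda\chi(\lambda)\delta_\lambda$ there.

Take $\omega\in\Cc((-A-2,A_0+2))$ with $\omega=1$ on $[-A-1,A_0+1]$, and write $z=x+iy$. By Lemma~\ref{l:growth}, this Laplacian can be tested against $\omega(x)\hat f(z)$, giving
\[
\sum_\lambda\chi(\lambda)\,\omega(\Re\lambda)\,\hat f(\lambda)
=\frac1\pi\int\log|D(z)|\;\partial_z\big(\omega'(x)\hat f(z)\big)\,dx\,dy\;.
\]
The integrand is supported in two strips. After integration by parts, the strip on the right contributes
\[
-\frac1{2\pi}\int_{A_0+1}^{A_0+2}\omega'(x)\int_\R\frac{D'(z)}{D(z)}\,\hat f(z)\,dy\,dx=\langle\Ldis,rf\rangle\;,
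\]
by \eqref{e:inversion}. On the left strip we have $x\le-A-1$, so $|\hat f|+|\hat f'|\le C(1+|z|)^{-p}\|f\|_{A,p}$. By Lemma~\ref{l:growth}, its contribution is at most $C\|f\|_{A,p}$ for large $p$. The terms of the sum with $\Re\lambda\le-A$ satisfy the same bound. Together with \eqref{e:error}, this proves the estimate.

Finally, \eqref{e:apriori} and \eqref{e:logD} give $\zeta(z)D(z)=\exp\langle\Ldis,(\kappa-r)e^{-zt}/t\rangle$ for large $\Re z$. The right-hand side is holomorphic and without zeros for $\Re z>-A$, and $A$ is arbitrary.
\end{proof}

\subsection{Transversely Gevrey structures}

Consider an atlas of foliated charts $(x',x'')$, where $x''$ is the transverse coordinate, with leafwise parallel frames of $E$ over their domains. On sections of $E$, write $\Theta=Z+\Xi$ for a matrix function $\Xi$. The changes of transverse coordinates, the changes of frames, the functions $Zx''$ and the matrices $\Xi$ are locally functions of $x''$ alone. If the atlas and frames can be chosen so that all of these functions are $s$-Gevrey, then $(\FF,\phi,E)$ is called \emph{transversely $s$-Gevrey}.

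\begin{lem}\label{l:smoothing}
Suppose that $(\FF,\phi,E)$ is transversely $s$-Gevrey. Then $M$ has an $s$-Gevrey structure, compatible with its smooth structure, for which $\FF$, $E$ and its connection are $s$-Gevrey. Moreover there are arbitrarily $C^1$-small vector fields $Y$ tangent to the leaves such that the flow $\phi'$ of Proposition~\ref{p:perturbation} and its lift are $s$-Gevrey.
\end{lem}

\begin{proof}
We adapt Whitney's smoothing argument \cite[Theorem~2.2.9]{Hir}. Cover $M$ by finitely many of the given charts. Suppose that a union $W$ of some of their domains has a Gevrey structure for which all transverse coordinates are Gevrey. Let $(U,x',x'')$ be the next chart.

Take a locally finite Gevrey partition of unity $\{\beta_j\}$ on $U\cap W$, with compact supports. Mollifying $\beta_jx'$, we get errors $e_j\in\Cc(U\cap W)$, with locally finite supports in $U\cap W$ and arbitrarily small $C^j$ norms, such that every $\beta_jx'+e_j$ is Gevrey. If these norms are small enough, then $e=\sum_je_j$ is smooth on $U$ and arbitrarily small in the strong $C^1$ topology. So $(x'+e,x'')$ is still a chart on $U$. It is Gevrey on $U\cap W$, and therefore it extends the structure to $U\cup W$, with all transverse coordinates Gevrey. This proves the first assertion by induction.

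The projection of $Z$ to $TM/T\FF$ is now Gevrey, so it has a Gevrey lift $Z_0$. Approximating $Z-Z_0$ by Gevrey sections of $T\FF$, we get $Y$ with $Z+Y$ Gevrey. In the given frames, $\Theta'=Z+Y+\Xi$, which is also Gevrey.
\end{proof}

\subsection{The exact formula}

\begin{lem}\label{l:nuclear}
Under the Gevrey hypotheses of Lemma~\ref{l:entries}, and for every $R$, there are constants $C,c''>0$ with the following property. If $\|f\|_{s,R}<\infty$, then $D_i(f;y)=\det(1-y\widetilde\bT)$ for an operator $\widetilde\bT$ on $\ell^2$ whose $j$th singular value is at most $C\|f\|_{s,R}\exp(-c''j^{1/(ns)})$.
\end{lem}

\begin{proof}
Let $\vartheta_s(y)=\sign(y)|y|^{1/s}$. For small $\delta>0$, set
\[
\widetilde\bT_{ba}=\exp\big(-\delta\vartheta_s(G_b)+\delta\vartheta_s(G_a)\big)\,\bT_{ba}\;.
\]
If $G_b-G_a>c\,(|a|+|b|)$, then $\vartheta_s(G_b)-\vartheta_s(G_a)$ is at least a positive constant times $(|a|+|b|)^{1/s}$, by \eqref{e:frames}, and $|\bT_{ba}|\le C\|f\|_{L^1}$. For the other pairs, the exponential factor is at most $\exp(C\delta(|a|+|b|)^{1/s})$, and Lemma~\ref{l:entries} applies. So, for small $\delta$, there is some $c_1>0$ such that all entries satisfy
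\[
|\widetilde\bT_{ba}|\le C\|f\|_{s,R}\exp\big(-c_1(|a|+|b|)^{1/s}\big)\;.
\]
There are $O(k^n)$ indices with $|b|\le k$, so truncating the rows gives the bound on the singular values. The matrices $\widetilde\bT^m$ and $\bT^m$ have the same diagonal entries. Hence the determinants agree by \eqref{e:traces} and \eqref{e:logdet}.
\end{proof}

\begin{thm}\label{t:exact}
Let $\phi$ be transversely hyperbolic, and suppose that $(\FF,\phi,E)$ is transversely $s$-Gevrey for some $s>1$. Then $\sum_{|\lambda|\le R}\dim H^i_\lambda=O(R^{ns+1})$, and
\[
\sum_i(-1)^i\sum_\lambda\dim H^i_\lambda\;e^{\lambda t}=\Ldis
\]
as distributions on $\R_+$, the series being absolutely convergent on every test function. If $\phi$ is simple, then the right-hand side is \eqref{e:Guillemin}, with the weights of Proposition~\ref{p:Ldis}.
\end{thm}

\begin{proof}
By Lemma~\ref{l:smoothing} and Proposition~\ref{p:perturbation}, we can assume that all data are $s$-Gevrey. Choose $X_j$, $\rho$, the charts, the trivializations, $\theta_\alpha$ and $g$ to be $s$-Gevrey as well.

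For a suitable $R_0$, Leibniz's rule gives $\|f_z\|_{s,R_0}\le Ce^{C|z|}$. By Lemma~\ref{l:nuclear}, at most $C(1+|z|)^{ns}$ singular values of the corresponding operator $\widetilde\bT$ are needed for the sum of the remaining ones to be bounded. Each singular value is at most $Ce^{C|z|}$. The determinant is bounded by the product of the numbers $1+s_j$, where $s_j$ are the singular values. Therefore
\[
\log|D_i(z)|\le C(1+|z|)^{ns+1}\;.
\]
Jensen's formula and Lemma~\ref{l:orders} give the counting bound. Since $\Re\lambda$ is bounded above, the series converges as stated and defines a distribution.

Now let $f\in\Cc(\R_+)$ be $s$-Gevrey. By Lemma~\ref{l:nuclear} and Lidskii's theorem \cite[Theorem~III.8.4]{GK}, $\Tr^\flat T_i$ is the absolutely convergent sum of the inverses of the zeros of $D_i(f;\cdot)$. So, by Proposition~\ref{p:Riesz} and \eqref{e:Euler},
\[
\langle\Ldis,f\rangle=\sum_{\mu\ne0}\mu\sum_i(-1)^i\dim(\CC^i_G)_\mu
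=\sum_\lambda\chi(\lambda)\,\hat f(\lambda)\;.
\]
Such functions $f$ are dense in $\Cc(\R_+)$, so both distributions agree.
\end{proof}

\section{Applications}\label{s:applications}

\subsection{Anosov flows}

Let $\phi$ be an Anosov flow whose strong unstable foliation $\FF$ is smooth, and take $E$ trivial. Then $\Sigma$ is dual to the stable bundle $E^s$, so $\Phi^t$ contracts it. Thus $\phi$ is transversely hyperbolic with $\Gamma=\Sigma\setminus0$. It is also simple.

\begin{cor}\label{c:Anosov}
For such a flow, $\Theta$ has discrete spectrum with finite multiplicities on the reduced leafwise cohomology $\bar H^i(\FF)$. The formula
\[
\sum_i(-1)^i\sum_\lambda\dim\bar H^i(\FF)_\lambda\;e^{\lambda t}
=\sum_c\ell(c)\sum_{k\ge1}
\frac{\sign\det(1-\phi_*^{k\ell(c)}|T_x\FF)}{|\det(1-\phi_*^{k\ell(c)}|E^s_x)|}\,\delta_{k\ell(c)}
\]
holds in the sense of Theorem~\ref{t:local}. It holds exactly if $(\FF,\phi)$ is transversely Gevrey.
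\end{cor}

\subsection{Anosov diffeomorphisms}

\begin{thm}\label{t:diffeo}
Let $\varphi$ be an Anosov diffeomorphism of $M$ whose unstable foliation $\FF$ is smooth. Then $\varphi^*$ is of finite type on $\bar H^i(\FF)$ at every $\mu\ne0$. For every $r>0$, it has finitely many eigenvalues with $|\mu|\ge r$, and
\[
\sum_{\varphi^m(x)=x}\frac{\sign\det(1-\varphi^m_*|T_x\FF)}{|\det(1-\varphi^m_*|E^s_x)|}
=\sum_i(-1)^i\sum_{|\mu|\ge r}\dim\bar H^i(\FF)_\mu\;\mu^m+O(r^m)\;.
\]
If $M$, $\FF$ and $\varphi$ are Gevrey, then, for every $m\ge1$, the left-hand side equals the absolutely convergent sum over all eigenvalues.
\end{thm}

\begin{proof}
Let $\Phi$ be the pull-back of covectors by $\varphi$, and let $\Sigma=N^*\FF$. Take $\tau\in\mathbb N$ with $|\Phi^\tau\xi|\le|\xi|/2$ on $\Sigma$, and put $G(\xi)=-\sum_{j=0}^{\tau-1}|\Phi^j\xi|$. Then $G(\Phi\xi)-G(\xi)\ge|\xi|/2$ on $\Sigma$. So \eqref{e:key} holds for all integers $t\ge1$, and $\CC_G$ is the complex of smooth leafwise forms.

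Set $T=K\varphi^*$. In Proposition~\ref{p:Ldis}, Section~\ref{s:T} and Lemma~\ref{l:nuclear}, the integral over $t$ served only to impose the condition $\eta(Z)=0$, which is now absent from the definition of $\Sigma$. So those proofs apply with that integral omitted. They show that $\Str^\flat T^m=\Str^\flat(\varphi^m)^*$, which is the left-hand side of the formula \cite{AB}. They also show that the series \eqref{e:logdet} define entire functions $D_i(y)$, whose zeros are the inverses of the nonzero eigenvalues of $T_i$, with their multiplicities.

As in Proposition~\ref{p:eigenspaces}, the splittings of $T$ descend to $\bar H^i(\FF)$, where $T$ induces $\varphi^*$. Hence $\prod_iD_i(y)^{(-1)^i}$ has order $\sum_i(-1)^i\dim\bar H^i(\FF)_\mu$ at $1/\mu$. Subtract from its logarithmic derivative the polar parts in $\{|y|\le1/r\}$, and apply Cauchy's estimates, to get the formula. In the Gevrey case, apply Lidskii's theorem to $\widetilde\bT^m$ instead.
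\end{proof}

\subsection{Flows tangent to the leaves}

\begin{cor}\label{c:finite}
Suppose that some vector field tangent to $\FF$ has a flow that uniformly contracts $TM/T\FF$. Then the cohomology of $(C^\infty(M;\Lambda),d)$ has finite dimension for every leafwise flat bundle $E$. In particular, this holds for every smooth weak stable or weak unstable foliation of an Anosov flow.
\end{cor}

\begin{proof}
Lift the flow by parallel transport. Then $\Gamma=\Sigma\setminus0$, and $\Theta=[d,\iota_Z]$ vanishes on $H^i(\CC)$. So $H^i(\CC)=H^i_0$, and Theorem~\ref{t:spectrum} applies.
\end{proof}

\subsection{Examples}\label{ss:examples}

By Proposition~\ref{p:perturbation}, each of the following examples can be perturbed by any $C^1$-small vector field tangent to the leaves. This does not change the transverse structure.

\begin{ex}
Let $E^s_x$ and $E^u_x$ consist of the vectors of $T_xM$ whose images by $\phi^t_*$ tend to zero as $t\to+\infty$ and $t\to-\infty$, respectively. A covector with bounded trajectory annihilates both spaces. So $\phi$ is transversely hyperbolic if
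\[
T_xM=T_x\FF+\R Z(x)+E^s_x+E^u_x\quad(x\in M)\;.
\]
This includes the Axiom~A flows with the strong transversality condition, for any smooth invariant foliation. It also includes the partially hyperbolic flows with center bundle $T\FF+\R Z$.
\end{ex}

\begin{ex}
Let $M$ be the quotient of a Lie group, with Lie algebra $\mathfrak g$, by a cocompact lattice. Let $\FF$ be defined by a subalgebra $\mathfrak h$, and let $Z\in\mathfrak g$ normalize $\mathfrak h$. Then $\phi$ is transversely hyperbolic just when $\operatorname{ad}Z$ has no eigenvalue in $i\R$ on $\mathfrak g/(\mathfrak h+\R Z)$. The data are analytic, so Theorem~\ref{t:exact} applies.
\end{ex}

\begin{ex}
Let $B$ be a closed manifold, and let $\FF$ be the suspension of a homomorphism from $\pi_1B$ to the diagonal subgroup of $\operatorname{PGL}(q+1,\R)$, acting on $\R P^q$. A real diagonal matrix with distinct eigenvalues defines a foliated flow, which is Morse--Smale on each fiber. This flow has fixed points, and it is transversely hyperbolic and transversely analytic. The codimension is $q$, and there may be both compact and non-compact leaves.
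\end{ex}

\begin{ex}
Suppose that $\FF$ has codimension one. If $Z$ is transverse to the leaves, then $\Sigma=0$, and the transverse coordinates with $Zx''=1$ form an analytic structure. Theorem~\ref{t:exact} then gives a spectral form of the formula of \cite{AK} on $\R_+$.

In the setting of \cite{AKL2}, the flow is normalized to be the identity on the union $M^0$ of the preserved leaves. Then $\Sigma=N^*M^0$, and $\Phi^t$ is multiplication by $e^{\varkappa_Lt}$ over each leaf $L\subset M^0$, with $\varkappa_L\ne0$. So $\phi$ is transversely hyperbolic. In this case, $\CC$ consists of the leafwise currents whose wave front set lies in the conormal bundle of the repelling leaves, and it contains the currents conormal at those leaves studied in \cite{AKL1}.
\end{ex}

\end{document}
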